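\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\mc}{\mathcal}
\newcommand{\val}{\textnormal{val}}
\newcommand{\supp}{\textnormal{supp}}
\newcommand{\Corr}{\textnormal{Corr}}
\newcommand{\Tr}{\textnormal{Tr}}
\newcommand{\T}{\textnormal{T}}
\newcommand{\oh}[1]{\|#1\|_{\textnormal{OH}}}
\let\leq=\leqslant
\let\geq=\geqslant

\begin{document}

\title{Parallel Repetition for Entangled Multiplayer Games\\ via Analytic Continuation}
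\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\mc G$ be a $k$-player game with answer length $s$ and \emph{entangled} value at most $1-\epsilon$, whose query distribution $Q$ has no non-trivial Abelian embedding. We prove that for all $n$,
\[ \val^*(\mc G^{\otimes n})\leq \exp\left(-c\,\epsilon^5 n/s^3\right), \]
where $c>0$ depends only on $Q$. We also prove a concentration bound with this rate, and both bounds hold for the classical value as well. For these distributions, Bhangale, Braverman, Khot, Liu, Minzer and Mittal obtained an iterated-logarithm bound against classical players. The recent exponential bound for general multiplayer games is also classical. We give two further results:
\begin{enumerate}
\item Every game that is pairwise-connected with no marginal Abelian embeddings has exponential decay against entangled players once a \emph{single} player is anchored.
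\item Our bound is false without a hypothesis on $Q$, even classically and even if $s^3$ is replaced by any other fixed power of $s$. The rate $\Omega(1/s)$ of Raz's theorem already fails for three players with binary questions.
\end{enumerate}
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

A $k$-player game $\mc G=(\mc X,\mc A,Q,V)$ is played by a verifier and $k$ players who cannot communicate. The verifier draws questions $X=(X^1,\dots,X^k)$ from a distribution $Q$ over a finite set $\mc X=\mc X^1\times\dots\times\mc X^k$, and shows $X^j$ only to player $j$. The players reply with answers $A=(A^1,\dots,A^k)$ in a finite set $\mc A=\mc A^1\times\dots\times\mc A^k$, and they win if $V(X,A)=1$. The best winning probability of classical players is denoted $\val(\mc G)$. If the players may measure a shared quantum state, its supremum is denoted $\val^*(\mc G)$. We call $s=\max\{1,\log_2|\mc A|\}$ the answer length.

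In the parallel repetition $\mc G^{\otimes n}$, the players receive $n$ independent instances at once and must win all of them. One would like to know whether a value below $1$ decays exponentially in $n$, and at what rate.

For two classical players, Raz~\cite{Raz98} proved exponential decay. In Holenstein's form~\cite{Hol09}, a game of value $1-\epsilon$ has repeated value $\exp(-\Omega(\epsilon^3n/s))$. For two entangled players, Yuen~\cite{Yue16} proved polynomial decay, and exponential decay was established in 2026; see~\cite{Ope26,Jai26}.

For three or more classical players, Verbitsky~\cite{Ver96} showed that the value tends to zero. Effective bounds followed for particular query distributions~\cite{DHVY17,GHMRZ22,LLM26}. The work closest to ours, by Bhangale, Braverman, Khot, Liu, Minzer and Mittal~\cite{BBKLMM26}, connected the problem to Abelian embeddings. It gives the bound $1/\log\cdots\log n$ for distributions with no Abelian embeddings, and more generally for pairwise-connected distributions with no marginal Abelian embeddings. Braverman and Minzer~\cite{BM26} then proved exponential decay for XOR games, and Gemini~\cite{Gem26} proved it for all games; see the exposition by Mittal~\cite{Mit26}. That proof clones players and applies a Ramsey argument to their answers, which uses the fact that a classical strategy assigns answers to all questions simultaneously.

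Much less is known for three or more entangled players. Chung, Wu and Yuen~\cite{CWY15} proved exponential decay when the players' questions are independent. Zhao, Wang and Huang~\cite{ZWH26} proved exponential decay of the entangled bias under XOR repetition, for three-player XOR games of entangled bias below $1$ and for $k$-player XOR games of commuting-operator bias below $1$.

In this work we prove exponential decay against entangled players for every query distribution with no Abelian embeddings, and for every predicate.

\subsection{Our Results}

We use the terminology of~\cite{BBKLMM26}. Throughout, $k\geq2$.

\begin{definition}\label{defn:emb}
Let $Q$ be a distribution over $\mc X^1\times\dots\times\mc X^k$.
\begin{enumerate}
\item An \emph{Abelian embedding} of $Q$ consists of an Abelian group $G$ and maps $\sigma_j:\mc X^j\to G$ with $\sum_j\sigma_j(x^j)=0$ on $\supp(Q)$. If in every such embedding all the maps are constant, then $Q$ has \emph{no Abelian embeddings}.
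\item $Q$ is \emph{pairwise-connected} if, for all $j\neq l$, the support of its marginal on players $j,l$ is a connected bipartite graph on $\mc X^j\sqcup\mc X^l$.
\item $Q$ has \emph{no marginal Abelian embeddings} if, for two different players $j$, the marginal $Q^{-j}$ on the other $k-1$ players has no Abelian embeddings.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:main}
Let $Q$ have no Abelian embeddings. There is a constant $c=c(Q)>0$ such that the following holds for every game $\mc G=(\mc X,\mc A,Q,V)$, every $\epsilon\in(0,1]$ and every $n\in\N$. Under any entangled strategy for $\mc G^{\otimes n}$,
\[ \Pr\big[\text{at least }(\val^*(\mc G)+\epsilon)\,n\text{ coordinates are won}\big]\leq 2\exp\left(-\frac{c\,\epsilon^5 n}{s^3}\right). \]
In particular, if $\val^*(\mc G)\leq1-\epsilon$, then $\val^*(\mc G^{\otimes n})\leq\exp(-c\,\epsilon^5n/s^3)$.

Both statements also hold for classical strategies, with $\val$ in place of $\val^*$.
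\end{theorem}

This strengthens \cite[Theorem 7.1]{BBKLMM26} under the same hypothesis on $Q$. The main theorem of that work allows some distributions that do have Abelian embeddings. We cover all of them after a small change to the game.

Given a player $j$ and $\eta\in(0,1)$, let $\mc G_{j,\eta}$ be the game in which the verifier samples $X\sim Q$ and then, with probability $\eta$, replaces $X^j$ by a new symbol $\perp$ and accepts all answers. Then $\val^*(\mc G_{j,\eta})=\eta+(1-\eta)\val^*(\mc G)$. This is the anchoring of Bavarian, Vidick and Yuen~\cite{BVY17}, applied to one player instead of all of them.

\begin{corollary}\label{cor:anchor}
Let $Q$ be pairwise-connected with no marginal Abelian embeddings. There is a player $j$ such that for every $\eta\in(0,1)$ and every game $\mc G$ with query distribution $Q$ and $\val^*(\mc G)\leq1-\epsilon$,
\[ \val^*(\mc G_{j,\eta}^{\otimes n})\leq\exp(-c\,\epsilon^5n/s^3),\qquad c=c(Q,\eta)>0. \]
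\end{corollary}

It is natural to ask whether Theorem~\ref{thm:main} holds for all $Q$. It does not.

\begin{theorem}\label{thm:lower}
For every integer $D\geq2$ there is a query distribution $Q$ on $2^{D-1}+2$ players with the following property. For every $n=B^D$ with $B\geq 2$ an integer, some game $\mc G$ with query distribution $Q$ satisfies
\[ \val(\mc G)\leq1-\frac1{|\supp(Q)|},\qquad s=O_D(n^{1/D}\log n),\qquad \val(\mc G^{\otimes n})\geq n^{-O_D(1)}. \]
For $D=2$, one may instead take $Q$ uniform over $\{(1,0,0),(0,1,0),(0,0,1)\}$, and then also $\val^*(\mc G)\leq2/3$.
\end{theorem}

So for these fixed distributions, no bound of the form $\exp(-c\,n/s^{C})$ with $C<D$ is possible. Taking $D=4$ shows that the classical statement in Theorem~\ref{thm:main} fails for some ten-player distribution. The three-player distribution above lies in the class of~\cite{BBKLMM26}, so Raz's dependence on $s$ fails within that class.

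We do not settle whether the entangled value of an \emph{unmodified} game decays when $Q$ has an Abelian embedding. This includes part of the class of~\cite{BBKLMM26}, such as the GHZ distribution. We also do not claim that the exponents $5$ and $3$ are optimal.

\subsection{Special Cases}

\paragraph{Connected and playerwise connected games.}
The distributions in these classes~\cite{DHVY17,GHMRZ22} have no Abelian embeddings, once questions that are never asked are removed \cite[Lemma 4.9]{BBKLMM26}. Theorem~\ref{thm:main} therefore gives exponential decay and concentration for them against entangled players.

\paragraph{Games in which any two questions determine the third.}
Let $Q$ be uniform over the triples with $xyz=1$ in the alternating group $A_5$. No two such triples differ in exactly one entry, so $Q$ is neither connected nor playerwise connected. Consider an Abelian embedding, normalized so that $\sigma_j(1)=0$. Setting $x=1$ or $y=1$ gives $\sigma_1(g)=\sigma_2(g)=-\sigma_3(g^{-1})$, and hence $\sigma_1$ is a homomorphism. Since $A_5$ is perfect, all three maps vanish, and Theorem~\ref{thm:main} applies.

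\paragraph{Pairwise-connected $3$-player games.}
A connected bipartite graph has no Abelian embeddings. So Corollary~\ref{cor:anchor} applies to every pairwise-connected $3$-player game.

\subsection{Organization}

Section~\ref{sec:overview} outlines the proofs, and Section~\ref{sec:prelim} collects notation and standard facts. Sections~\ref{sec:gluing} and~\ref{sec:noise} prove a correlation bound for matrix-valued functions under complex noise. Section~\ref{sec:games} defines entangled strategies. Section~\ref{sec:main} proves Theorem~\ref{thm:main} and Corollary~\ref{cor:anchor}, and Section~\ref{sec:lower} proves Theorem~\ref{thm:lower}.

\section{Overview}\label{sec:overview}

\subsection{Setup}

Write $v=\val^*(\mc G)$, and fix a strategy for $\mc G^{\otimes n}$. As in~\cite{IK10}, concentration follows if a random set of $t$ coordinates is won with probability at most about $(v+\epsilon/2)^t$.

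Let $Q^\times$ be the product of the $k$ marginals of $Q$, and let $Q_z=(1-z)Q+zQ^\times$. Let $u(z)$ be the probability of winning the $t$ tested coordinates when they are drawn from $Q$ and the \emph{untested} coordinates are drawn from $Q_z$. We want to bound $u(0)$.

For real $z\gtrsim st/(\epsilon^2n)$, the tested coordinates are hidden among many coordinates whose questions are independent. The embedding argument for free entangled games~\cite{CS14,JPY14,CWY15} then gives $u(z)\leq2(v+\epsilon/4)^t$. This step uses nothing about the support of $Q$.

\subsection{Removing the Noise}

The function $u$ is a polynomial. Our main technical result, Theorem~\ref{thm:complex}, implies that if $Q$ has no Abelian embeddings, then $|u(z)|\leq|\mc A|^t$ on a complex disc whose radius depends only on $Q$. Since $u$ is small on a segment that ends very near the origin, the two-constants theorem shows that $u(0)$ is small too. The loss is a factor $\exp\big(O(st\sqrt{st/(\epsilon^2n)})\big)$, which is affordable for $t\approx\epsilon^4n/s^3$. Extrapolating between input distributions is in the spirit of the lower bounds for set disjointness in~\cite{Razb03,She16}.

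\subsection{Correlations under Complex Noise}

Theorem~\ref{thm:complex} replaces the inverse theorem of~\cite{BKLM24} that is used in~\cite{BBKLMM26}. Its proof uses the gluing operation of Braverman and Minzer~\cite{BM26}, which eliminates some players by Cauchy--Schwarz and doubles the others. Haagerup's inequality makes gluing valid for matrices, as in~\cite{DSV15,ZWH26}. In~\cite{BM26,ZWH26}, a cancelling sequence of questions guides the gluings until no player remains.

We instead keep one copy of a chosen player, and stop when its question can be switched between two prescribed values with all other questions fixed. It follows that the other players, averaged given the chosen player's question, have exponentially small weight on high degrees. This lets us apply noise at a small complex rate to one player. The three-lines theorem then extends the bound to all players at once.

\subsection{Games with Abelian Embeddings}

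For Theorem~\ref{thm:lower}, each answer names its coordinate and describes the player's whole input, as in~\cite{FV02}. The verifier accepts only inputs on a fixed level set of an iterated sum of squares, following Behrend~\cite{Beh46} and Rankin~\cite{Ran61}. To shorten the answers, we arrange the coordinates in a tree and describe each subtree not containing the named coordinate by a single number. The other players certify that this number is a low-degree polynomial in the question.

\section{Preliminaries}\label{sec:prelim}

We write $[n]=\{1,\dots,n\}$ and $\exp(x)=e^x$. Superscripts index players and subscripts index coordinates. For matrices, $\|\cdot\|$ is the operator norm, $\|\cdot\|_p$ is the Schatten norm, and a bar denotes entrywise conjugation. All Hilbert spaces are finite-dimensional.

\subsection{Distributions and Noise Operators}

Let $Q^j$ be the marginal of $Q$ on player $j$, and set
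\[ Q^\times=Q^1\times\dots\times Q^k,\qquad Q_z=(1-z)Q+zQ^\times\quad(z\in\C). \]
If $Q$ has no Abelian embeddings, then it is pairwise-connected and each $Q^j$ has full support \cite[Remark 1]{BBKLMM26}.

For $\lambda\in\C$, define $\T_\lambda$ on $L^2(Q^j)$ by $\T_\lambda f=\lambda f+(1-\lambda)\E f$. For a vector $\lambda\in\C^n$, let $\T_\lambda=\T_{\lambda_1}\otimes\dots\otimes\T_{\lambda_n}$. This operator is symmetric for the bilinear form $\E[fg]$, and it is a Markov operator when $\lambda\in[0,1]^n$.

\subsection{Matrix-Valued Functions}

Let $F$ be a function from a finite probability space to square matrices of some fixed size. We call $F$ \emph{contractive} if $\|F(x)\|\leq1$ for all $x$. Linear maps on scalar functions act on $F$ entrywise, and Markov operators preserve contractivity. Define
\[ \oh{F}=\sup_{\|X\|_4,\|Y\|_4\leq1}\Big(\E_x\|XF(x)Y\|_2^2\Big)^{1/2}. \]
The first item below is Haagerup's Cauchy--Schwarz inequality~\cite{Haa85}. We include its short proof.

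\begin{lemma}\label{lem:oh}
Let $F,G$ be matrix-valued functions on the same probability space.
\begin{enumerate}
\item $\|\E[F\otimes G]\|\leq\oh F\,\oh G$.
\item $\oh F^2=\|\E[F\otimes\overline F]\|$. In particular, $\oh F\leq1$ if $F$ is contractive.
\item If $M,K$ are linear maps between $L^2$ spaces with $\|Mf\|_2\leq\|Kf\|_2$ for all scalar $f$, then $\oh{MF}\leq\oh{KF}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Identify $F\otimes\overline G$ with the map $Z\mapsto FZG^*$. Then
\[ \|\E[F\otimes\overline G]\|=\sup_{\|Z\|_2,\|Z'\|_2\leq1}\big|\E\Tr(Z'^*FZG^*)\big|. \]
By the singular value decomposition, $Z=YY'^*$ and $Z'=X^*X'$, where the four factors have Schatten $4$-norm at most $1$. The trace equals $\Tr\big((XFY)(X'GY')^*\big)$. Cauchy--Schwarz and $\oh{\overline G}=\oh G$ give Item~1, and with it one inequality in Item~2. For the other, take $G=F$, $Z=YY^*$ and $Z'=X^*X$. For Item~3, apply the hypothesis to each entry of $XFY$.
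\end{proof}

Let $\nu$ be a distribution over $\prod_{p\in P}\Sigma^p$, where $P$ is a finite set of players. For matrix-valued functions $F^p$ on $(\Sigma^p)^n$, of arbitrary matrix sizes, we write
\[ \Corr_\nu\big((F^p)_{p\in P}\big)=\Big\|\E_{x\sim\nu^{\otimes n}}\bigotimes_{p\in P}F^p(x^p)\Big\|. \]

\subsection{Quantum States}

Let $D(\rho\|\sigma)=\Tr\,\rho(\ln\rho-\ln\sigma)$ be the relative entropy, and let $\textnormal{Fid}(\rho,\sigma)=\|\sqrt\rho\sqrt\sigma\|_1$. The following facts are standard; see~\cite{Tom16,Wat18}.

\begin{fact}\label{fact:quantum}
\begin{enumerate}
\item If $\rho,\sigma$ are states and $\rho\leq C\sigma$, then $D(\rho\|\sigma)\leq\ln C$.
\item For states $\rho,\sigma$, we have $D(\rho\|\sigma)\geq-2\ln\textnormal{Fid}(\rho,\sigma)\geq2-2\,\textnormal{Fid}(\rho,\sigma)$.
\item Conditional von Neumann entropy satisfies $H(Y_1\dots Y_N|B)\leq\sum_iH(Y_i|B)$.
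\item (Uhlmann) For vectors $\xi,\xi'\in\mc H\otimes\mc H'$, there is a unitary $U$ on $\mc H$ with $\langle(U\otimes I)\xi,\xi'\rangle=\textnormal{Fid}(\Tr_{\mc H}\,\xi\xi^*,\Tr_{\mc H}\,\xi'\xi'^*)$.
\end{enumerate}
\end{fact}

\section{Abelian Embeddings, Words, and Gluing}\label{sec:gluing}

\begin{definition}[Gluing~\cite{BM26}]
Let $\nu$ be a distribution with player set $P$, and let $J\subsetneq P$. The distribution obtained by \emph{gluing over $J$} has a first and a second copy of each player in $P\setminus J$. It is sampled by drawing $x,\tilde x\sim\nu$ conditionally independently given $x^J=\tilde x^J$, and outputting $(x^{P\setminus J},\tilde x^{P\setminus J})$. Here the common value $x^J$ is drawn from the marginal of $\nu$.
\end{definition}

Each copy of a player has the same marginal as that player. Gluing commutes with taking the $n$-fold product of the distribution. This section proves the following.

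\begin{proposition}\label{prop:flip}
Let $Q$ have no Abelian embeddings, let $j\in[k]$, and let $a\neq b\in\mc X^j$. Finitely many gluings turn $Q$ into a distribution $\nu$ with the following property. For some copy $p_0$ of player $j$, two points of $\supp(\nu)$ agree outside $p_0$ and take the values $a$ and $b$ at $p_0$.
\end{proposition}

For a finite set $\Sigma$, let $W(\Sigma)$ be the group with generators $q\in\Sigma$ and relations $q^2=1$. A word is \emph{null} if it equals $1$ in $W(\Sigma)$, that is, if deleting pairs of adjacent equal letters reduces it to the empty word. A sequence $e_1,\dots,e_N\in\supp(\nu)$ gives each player $p$ the word $e_1^p\cdots e_N^p$. We call the sequence a \emph{witness} for $(p_0,a,b)$ if the word of $p_0$ is conjugate to $ab$ and all other words are null.

The proposition is the combination of Lemmas~\ref{lem:witness} and~\ref{lem:shorten} below.

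\subsection{No Abelian Embeddings Implies a Witness}

Groups of this kind were used to study XOR games in~\cite{BH23}. The commutator argument is the standard one for subgroups of a direct product that surject onto pairs of factors~\cite{BrM09}.

\begin{lemma}\label{lem:witness}
If $Q$ has no Abelian embeddings, then it has a witness for $(j,a,b)$, for all $j\in[k]$ and $a\neq b\in\mc X^j$.
\end{lemma}
\begin{proof}
Let $\Gamma_j\leq W(\mc X^j)$ consist of the elements of even length, and let $\Gamma=\prod_j\Gamma_j$. The tuples of words given by even-length sequences in $\supp(Q)$ form a subgroup $H\leq\Gamma$. It suffices to show that $H=\Gamma$. Let $\gamma_1=\Gamma$ and $\gamma_{m+1}=[\gamma_m,\Gamma]$ be the lower central series.

First we show that $\gamma_{k-1}\subseteq H$. Let $j\neq l$. If $e,\tilde e\in\supp(Q)$ agree on player $l$, then $e\tilde e\in H$ has $l$-component $1$ and $j$-component $e^j\tilde e^j$. By pairwise connectivity, these $j$-components generate $\Gamma_j$. So every $g\in\Gamma_j$ is the $j$-component of an element of $H$ whose $l$-component is trivial. Given elements $g_l\in\Gamma_j$ for $l\neq j$, lift each $g_l$ in this way and take the iterated commutator of the $k-1$ lifts. Its $j$-component is the iterated commutator of the $g_l$, and its other components are trivial. As $j$ and the $g_l$ vary, these elements generate $\gamma_{k-1}$.

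Next we show that $H\gamma_2=\Gamma$. Let $G$ be the Abelian group $\Gamma/H\gamma_2$, fix $e_0\in\supp(Q)$, and let $\sigma_j(q)\in G$ be the class of $qe_0^j\in\Gamma_j$. For $e\in\supp(Q)$, the sum $\sum_j\sigma_j(e^j)$ is the class of $ee_0\in H$, which is $0$. Thus each $\sigma_j$ is constant, with value $\sigma_j(e_0^j)=0$. The elements $qe_0^j$ generate $\Gamma$, so $G$ is trivial.

Finally, modulo $\gamma_{m+1}$, an iterated commutator of $m$ elements depends only on their classes modulo $\gamma_2$. Hence $H\gamma_2=\Gamma$ implies $\gamma_m\subseteq H\gamma_{m+1}$ for all $m$. Therefore $\Gamma=H\gamma_{k-1}=H$.
\end{proof}

\subsection{Shortening a Witness by Gluing}

Read a word $w$ of length $N$ from left to right using a stack. If the current letter equals the top letter, pop it and call the position \emph{closing}. Otherwise, push the letter and call the position \emph{opening}. The \emph{pattern} of $w$ is the string in $\{0,1\}^N$ that has a $1$ at each opening position. We order patterns lexicographically.

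For an opening position $i$, set $\varphi(i)=i$. For a closing position $i$, let $\varphi(i)$ be the position of the letter that it pops. The value $\varphi(i)$ depends only on the first $i$ entries of the pattern, and $w\circ\varphi=w$. The use of this map to guide gluings comes from~\cite{BM26}; see also~\cite{ZWH26}.

\begin{lemma}\label{lem:pattern}
Let $w$ be a null word with map $\varphi$, and let $w'$ be a word of the same length with a smaller pattern. Then $w'\circ\varphi$ is null, and its pattern is smaller than that of $w$.
\end{lemma}
\begin{proof}
As $w$ is null, the pairs $\{\varphi(i),i\}$, for closing $i$, form a non-crossing perfect matching. The word $w'\circ\varphi$ has equal letters on each pair, so it is null.

Let $i$ be the first position where the patterns of $w$ and $w'$ differ. It is opening for $w$ and closing for $w'$. The two words have the same map on positions before $i$, and $\varphi(i)=i$. So $w'\circ\varphi$ and $w'$ have the same first $i$ letters, and hence the same first $i$ pattern entries.
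\end{proof}

\begin{lemma}\label{lem:shorten}
Suppose that a distribution has a witness for $(p_0,a,b)$, where $a\neq b$. After finitely many gluings, two supported points differ only at one copy of $p_0$, where they take the values $a$ and $b$.
\end{lemma}
\begin{proof}
We induct on the length $N$ of the witness, which is even and positive. If $N=2$, the word of $p_0$ is $ab$ or $ba$, and every other word consists of two equal letters. So $e_1,e_2$ are the required points.

Let $N>2$, and let $w_0$ be the word of $p_0$. Two cyclically adjacent letters of $w_0$ must be equal. Otherwise $w_0^m$ would have reduced length $mN$ for all $m$, while a fixed conjugate of $(ab)^m$ has reduced length $2m+O(1)$. Rotating the sequence conjugates every word, so we may assume that the first two letters of $w_0$ are equal.

Call a player \emph{bad} if the first two letters of its word differ, that is, if its pattern starts with $11$. Suppose that a bad player exists. Let $J$ be the set of players with the largest pattern, and let $\varphi$ be the map of that pattern. All players in $J$ are bad, so $p_0\notin J$ and their words are null. Glue over $J$, and replace each $e_i$ by
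\[ \big(e_i^{P\setminus J},\ e_{\varphi(i)}^{P\setminus J}\big). \]
This point is supported because $e_i^J=e_{\varphi(i)}^J$. A player outside $J$ with word $w'$ is replaced by two copies, with words $w'$ and $w'\circ\varphi$. Rename the first copy of $p_0$ as $p_0$; its word is unchanged. By Lemma~\ref{lem:pattern}, the new sequence is again a witness, and the largest pattern has strictly decreased.

There are finitely many patterns of length $N$, so repeating this step eventually leaves no bad player. Then $e_1=e_2$, and deleting these two points gives a witness of length $N-2$.
\end{proof}

\section{Correlations under Complex Noise}\label{sec:noise}

In this section, $Q$ has no Abelian embeddings. All constants depend only on $Q$, and not on $n$ or on the sizes of the matrices.

\begin{theorem}\label{thm:complex}
There is $r=r(Q)\in(0,1]$ such that for all $n$, all contractive functions $F^j$ on $(\mc X^j)^n$, and all $z\in\C$ with $|z|\leq r$,
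\[ \Big\|\sum_{x\in\mc X^n}Q_z^{\otimes n}(x)\bigotimes_{j=1}^kF^j(x^j)\Big\|\leq1. \]
\end{theorem}

We deduce this from the case in which only one player is subject to noise.

\begin{lemma}\label{lem:oneplayer}
There are $\gamma>0$ and $C\geq1$ such that for all $n$, all contractive $F^1,\dots,F^k$, all $j\in[k]$, and all $\lambda\in\C^n$ with $\|\lambda\|_\infty\leq1+\gamma$,
\[ \Corr_Q(F^1,\dots,\T_\lambda F^j,\dots,F^k)\leq C. \]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:complex}]
The first step is the convexity argument behind Bochner's tube theorem. For $\sigma\in(\C^n)^k$, put $\lambda^j_i=\exp(-(\sigma_i^j)^2)$ and
\[ \Psi(\sigma)=\E_{x\sim Q^{\otimes n}}\bigotimes_{j=1}^k(\T_{\lambda^j}F^j)(x^j). \]
This is a polynomial in the $\lambda_i^j$, and $|\lambda_i^j|\leq\exp((\operatorname{Im}\sigma_i^j)^2)$. So $\Psi$ is entire, and it is bounded wherever $\operatorname{Im}\sigma$ is bounded. Let $\mc Y$ be the set of $y\in(\R^n)^k$ such that $\|\Psi(\sigma)\|\leq C$ whenever $\operatorname{Im}\sigma=y$.

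The set $\mc Y$ is convex. To see this, take $y,y'\in\mc Y$ and any $\sigma$ with $\operatorname{Im}\sigma=y$. For unit vectors $\xi,\xi'$, apply the three-lines theorem to $\zeta\mapsto\langle\xi,\Psi(\sigma+\zeta(y'-y))\xi'\rangle$ on the strip $0\leq\operatorname{Im}\zeta\leq1$.

Let $\tau=\sqrt{\ln(1+\gamma)}$. If $\sigma^l$ is real, then $\T_{\lambda^l}F^l$ is contractive. So by Lemma~\ref{lem:oneplayer}, $\mc Y$ contains every $y$ that is supported on one player's block and has $\|y\|_\infty\leq\tau$. By convexity, $\mc Y$ contains every $y$ with $\|y\|_\infty\leq\tau/k$. The map $\sigma\mapsto\exp(-\sigma^2)$ is open, so the image of the disc $|\sigma|<\tau/k$ contains a disc $|\lambda-1|\leq\delta$ with $\delta\in(0,1]$. We conclude that
\begin{equation}\label{eq:allplayers}
\Corr_Q(\T_\lambda F^1,\dots,\T_\lambda F^k)\leq C\qquad\text{whenever }|\lambda_i-1|\leq\delta\text{ for all }i\in[n].
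\end{equation}

The second step writes $Q_z$ as an average. For $\lambda\in\C$, let $Q^{[\lambda]}$ be the complex measure on $\mc X$ defined by
\[ \sum_xQ^{[\lambda]}(x)\prod_jf^j(x^j)=\E_{x\sim Q}\prod_j(\T_\lambda f^j)(x^j). \]
It is a polynomial of degree at most $k$ in $\lambda$, with $Q^{[1]}=Q$ and $Q^{[0]}=Q^\times$. Let $r=\delta^k/(2k)$, and let $|z|\leq r$. Draw $\omega$ from the unit circle with density
\[ 1+2\operatorname{Re}\sum_{l=1}^kz(-\delta)^{-l}\omega^{-l}\geq0 \]
with respect to the uniform measure, and set $\lambda=1+\delta\omega$. Then $\E(\lambda-1)^l=z(-1)^l$ for $1\leq l\leq k$. Hence $\E f(\lambda)=(1-z)f(1)+zf(0)$ for every polynomial $f$ of degree at most $k$, and in particular $\E Q^{[\lambda]}=Q_z$.

Averaging~\eqref{eq:allplayers} over $n$ independent copies of $\lambda$ proves the theorem with $C$ in place of $1$. Apply this bound to the $m$-fold tensor powers of the $F^j$, on $mn$ coordinates. This improves $C$ to $C^{1/m}$, and we let $m\to\infty$.
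\end{proof}

The rest of the section proves Lemma~\ref{lem:oneplayer}. Fix $j\in[k]$. A \emph{dual function} is a function on $(\mc X^j)^n$ of the form
\[ D(y)=\E_{x\sim Q^{\otimes n}}\Big[\bigotimes_{l\neq j}F^l(x^l)\ \Big|\ x^j=y\Big], \]
where the $F^l$ are contractive. Every dual function is contractive.

\subsection{An Inverse Inequality for Matrix-Valued Functions}

Fix $a\neq b\in\mc X^j$. Let $U_{ab}\subseteq L^2(Q^j)$ be the line orthogonal to the subspace $\{f:f(a)=f(b)\}$, and let $\Pi_{ab}$ be the orthogonal projection onto it. For $\lambda>0$, set
\[ K_\lambda=\big(I+(\lambda-1)\Pi_{ab}\big)^{\otimes n}. \]
The operator $I-\Pi_{ab}$ averages over $\{a,b\}$, so $K_\lambda$ is Markov when $\lambda\leq1$. There is an orthogonal decomposition $f=\sum_{d=0}^nf^{=d}$ such that $K_\lambda f=\sum_d\lambda^df^{=d}$ for all $\lambda$.

\begin{lemma}\label{lem:inverse}
There are $\theta\in(0,1]$ and $\rho\in(0,1)$ such that for every contractive $F$ on $(\mc X^j)^n$ and every dual function $D$,
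\[ \|\E[F\otimes D]\|\leq\oh{K_\rho F}^{\theta}. \]
\end{lemma}
\begin{proof}
Suppose that $\mu'$ is obtained from $\mu$ by gluing over $J$, and that the functions $F^p$ are contractive. Let $G(x^J)$ be the conditional expectation of $\bigotimes_{p\notin J}F^p$ given $x^J$. By Items~1 and~2 of Lemma~\ref{lem:oh},
\[ \Corr_\mu\big((F^p)_p\big)^2\leq\oh G^2=\|\E[G\otimes\overline G]\|=\Corr_{\mu'}\big((F^p,\overline{F^p})_{p\notin J}\big). \]
Apply this to the $g$ gluings of Proposition~\ref{prop:flip}, with $F^j=F$. We get that $\|\E[F\otimes D]\|^{2^g}$ is at most a correlation of contractive functions under $\nu$, in which $p_0$ carries $F$ or $\overline F$. Let $M$ be the operator that takes a function of $x^{p_0}$ to its conditional expectation under $\nu$ given all other questions. Since $M$ is real, Item~1 of Lemma~\ref{lem:oh} gives
\[ \|\E[F\otimes D]\|^{2^g}\leq\oh{M^{\otimes n}F}. \]

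Let $(a,y)$ and $(b,y)$ be the two supported points of Proposition~\ref{prop:flip}. For $f\in L^2(Q^j)$, the expected conditional variance satisfies
\[ \|f\|_2^2-\|Mf\|_2^2\geq\nu(a,y)\,\nu(b,y)\,|f(a)-f(b)|^2\geq(1-\rho^2)\,\|\Pi_{ab}f\|_2^2 \]
for some $\rho\in(0,1)$. Thus $0\leq M^*M\leq(I+(\rho-1)\Pi_{ab})^2$, and tensor powers preserve this inequality. Item~3 of Lemma~\ref{lem:oh} now gives $\oh{M^{\otimes n}F}\leq\oh{K_\rho F}$. Take $\theta=2^{-g}$.
\end{proof}

\subsection{Dual Functions Have Exponentially Small Tails}

Let $U\subseteq L^2(Q^j)$ be a subspace with orthogonal projection $\Pi_U$. We call $U$ \emph{damped} if there are $\gamma>0$ and $C$ such that $\oh{(I+\gamma\Pi_U)^{\otimes n}D}\leq C$ for all $n$ and all dual functions $D$.

\begin{lemma}\label{lem:line}
Each line $U_{ab}$ is damped.
\end{lemma}
\begin{proof}
Let $\theta$ and $\rho=e^{-\beta}$ be as in Lemma~\ref{lem:inverse}, and put $\kappa=\beta\cdot16^{-1/\theta}$. We claim that $\oh{D^{=d}}^2\leq4^{-m}$, where $m=\lfloor\kappa d\rfloor$. For $m=0$ this follows from Lemma~\ref{lem:oh}, so assume that $m\geq1$. Define
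\[ R=\left(\frac{I-K_{\exp(-1/d)}}{2}\right)^m. \]
This operator is real and positive semidefinite, and it preserves contractivity. Its eigenvalue in degree $d$ is $((1-e^{-1})/2)^m\geq4^{-m}$, and its eigenvalue in degree $d'$ is at most $(d'/d)^m$. Therefore
\[ \|K_\rho R\|\leq\max_{x\geq0}e^{-\beta x}(x/d)^m\leq\left(\frac m{\beta d}\right)^m\leq16^{-m/\theta}. \]
Apply Lemma~\ref{lem:inverse} to $F=R\overline D$. Together with Lemma~\ref{lem:oh}, it gives
\[ 4^{-m}\oh{D^{=d}}^2\leq\oh{R^{1/2}D}^2=\|\E[R\overline D\otimes D]\|\leq\oh{K_\rho R\overline D}^\theta\leq16^{-m}, \]
which proves the claim. Now take $\lambda=2^{\kappa/2}>1$. By orthogonality,
\[ \oh{K_\lambda D}^2\leq\sum_{d}\lambda^{2d}\oh{D^{=d}}^2\leq\sum_{d\geq0}2^{\kappa d}\,4^{1-\kappa d}=\frac4{1-2^{-\kappa}}.\qedhere \]
\end{proof}

\begin{lemma}\label{lem:sum}
If $U$ and $U'$ are damped, then so is $U+U'$.
\end{lemma}
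\begin{proof}
Let $A=I+\gamma\Pi_U$ and $B=I+\gamma'\Pi_{U'}$ be the operators in the definition. Both preserve $U+U'$ and act as the identity on its orthogonal complement. The contraction $A^{-1}B^{-1}$ preserves the norm only of vectors orthogonal to both $U$ and $U'$, so its norm on $U+U'$ is less than $1$. Hence for small $\gamma''>0$, the operator $M=I+\gamma''\Pi_{U+U'}$ satisfies $\|A^{-1}M^2B^{-1}\|\leq1$. For every scalar $f$,
\[ \|M^{\otimes n}f\|_2^2=\big\langle A^{\otimes n}f,\ (A^{-1}M^2B^{-1})^{\otimes n}B^{\otimes n}f\big\rangle\leq\|A^{\otimes n}f\|_2\,\|B^{\otimes n}f\|_2. \]
Sum this over the entries of $XDY$ and use Cauchy--Schwarz. We get $\oh{M^{\otimes n}D}^2\leq\oh{A^{\otimes n}D}\,\oh{B^{\otimes n}D}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:oneplayer}]
The lines $U_{ab}$ span the mean-zero functions, so that space is damped by Lemmas~\ref{lem:line} and~\ref{lem:sum}. In other words, $\oh{\T_{1+\gamma}^{\otimes n}D}\leq C$ for every dual function $D$. If $\|\lambda\|_\infty\leq1+\gamma$, then
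\[ \|\E[\T_\lambda F^j\otimes D]\|=\|\E[F^j\otimes\T_\lambda D]\|\leq\oh{\T_\lambda D}\leq\oh{\T_{1+\gamma}^{\otimes n}D}\leq C. \]
Take the smallest $\gamma$ and the largest $C$ over the $k$ players.
\end{proof}

\section{Multiplayer Games}\label{sec:games}

\begin{definition}[Entangled Strategy]
An entangled strategy for $\mc G=(\mc X,\mc A,Q,V)$ consists of a unit vector $\psi\in\mc H^1\otimes\dots\otimes\mc H^k$ and positive semidefinite operators $M^j_{q,b}$ on $\mc H^j$, for $q\in\mc X^j$ and $b\in\mc A^j$, with $\sum_bM^j_{q,b}=I$. On questions $x$, it produces answers $a$ with probability $\langle\psi,\bigotimes_jM^j_{x^j,a^j}\psi\rangle$. The value $\val^*(\mc G)$ is the supremum of the winning probability over all such strategies.
\end{definition}

\begin{definition}[Parallel Repetition]
In $\mc G^{\otimes n}$, the questions $x\in\mc X^n$ are drawn from $Q^{\otimes n}$. Player $j$ receives $x^j\in(\mc X^j)^n$ and returns $a^j\in(\mc A^j)^n$. Coordinate $i$ is won if $V(x_i,a_i)=1$, and the game is won if all coordinates are.
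\end{definition}

A strategy can be run on any question tuple, including one outside the support. When every $\mc H^j$ is one-dimensional, we obtain the classical strategies with private randomness. Shared randomness can always be fixed without decreasing the probability of a given event.

\section{Games with No Abelian Embeddings}\label{sec:main}

Fix $\mc G$ and $\epsilon$ as in Theorem~\ref{thm:main}. We treat the two models together. Either ``strategy'' means entangled strategy and $v=\val^*(\mc G)$, or all $\mc H^j$ are one-dimensional and $v=\val(\mc G)$.

Let $\alpha$ be the smallest positive probability of a point under $Q$ or $Q^\times$. If $v=0$ or $v+\epsilon>1$, the event in the theorem has probability zero. So assume that $v>0$ and $v+\epsilon\leq1$. Some supported question then has a winning answer, and hence $v\geq\alpha$. We use the parameters
\[ C_1=\frac k{\sqrt\alpha},\qquad L=\ln\frac{e|\mc A|}{\alpha}=O_Q(s),\qquad w=v+\frac\epsilon4. \]

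\begin{lemma}\label{lem:noisy}
Let $t,m\in\N$ with $m\geq144\,C_1^2\,tL/\epsilon^2$, and fix a strategy for $\mc G^{\otimes(m+t)}$. Choose a uniformly random set $T$ of $t$ coordinates. Draw the questions independently, from $Q$ inside $T$ and from $Q^\times$ outside $T$. Then all coordinates of $T$ are won with probability at most $w^t$.
\end{lemma}

We first derive the main results from this lemma.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a strategy for $\mc G^{\otimes n}$, and let $\pi$ be the probability that it wins at least $(v+\epsilon)n$ coordinates. Let $r$ be as in Theorem~\ref{thm:complex}, and set
\[ c_0=\frac r{(384\,C_1)^2},\qquad t=\left\lfloor\frac{c_0\epsilon^4n}{L^3}\right\rfloor,\qquad m_0=\frac{144\,C_1^2\,tL}{\epsilon^2},\qquad \eta_0=\frac{4m_0}n. \]
We show that $\pi\leq2\exp(-3c_0\epsilon^5n/(16L^3))$. If $t=0$, this bound exceeds $1$, so assume that $t\geq1$. The parameters satisfy
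\[ t\leq\frac{\epsilon n}4,\qquad m_0\geq4tL,\qquad \eta_0\leq\frac{r\epsilon^2}{256L^2}. \]

For $T\subseteq[n]$, let $M^j_{x^j}(a_T^j)$ be the sum of player $j$'s measurement operators on question $x^j$ over the answers that equal $a_T^j$ on $T$. With $T$ a uniformly random set of size $t$, define the polynomial
\[ u(z)=\E_T\ \E_{x_T\sim Q^{\otimes T}}\ \sum_{a_T\text{ winning on }x_T}\ \sum_{x_{[n]\setminus T}}Q_z^{\otimes(n-t)}(x_{[n]\setminus T})\,\Big\langle\psi,\bigotimes_jM^j_{x^j}(a_T^j)\,\psi\Big\rangle. \]
Theorem~\ref{thm:complex} bounds the innermost sum, and so $|u(z)|\leq|\mc A|^t$ for $|z|\leq r$.

For $z\in[\eta_0,1]$, the number $u(z)$ is the probability of winning $T$ in the following experiment. Each coordinate outside $T$ joins a set $S$ independently with probability $z$. Questions in $S$ are drawn from $Q^\times$, and all others from $Q$. Condition on $T\cup S$ and on the questions outside this union. What remains is the experiment of Lemma~\ref{lem:noisy} with $m=|S|$. Since $\E|S|\geq zn/2\geq2m_0$, a Chernoff bound gives
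\[ u(z)\leq w^t+\Pr[|S|<m_0]\leq w^t+e^{-m_0/4}\leq2w^t. \]

Apply Lemma~\ref{lem:twoconst} with the bounds $2w^t$ and $2|\mc A|^t$, whose ratio is at most $e^{tL}$. It gives
\[ u(0)\leq2w^t\exp\big(2tL\sqrt{\eta_0/r}\big)\leq2w^te^{\epsilon t/8}. \]
At $z=0$ the questions have distribution $Q^{\otimes n}$ and are independent of $T$. If at least $(v+\epsilon)n$ coordinates are won, then they contain $T$ with probability at least $(v+\epsilon-t/n)^t\geq(v+3\epsilon/4)^t$. Hence
\[ \pi\leq2e^{\epsilon t/8}\left(\frac{v+\epsilon/4}{v+3\epsilon/4}\right)^t\leq2e^{\epsilon t/8}\Big(1-\frac\epsilon2\Big)^t\leq2e^{-3\epsilon t/8}. \]
As $t\geq c_0\epsilon^4n/(2L^3)$ and $L=O_Q(s)$, this proves the concentration bound.

If $v\leq1-\epsilon$, it follows that the value of $\mc G^{\otimes n}$ is at most $2\exp(-c\epsilon^5n/s^3)$. The value of $\mc G^{\otimes mn}$ is at least the $m$-th power of the value of $\mc G^{\otimes n}$, so letting $m\to\infty$ removes the factor $2$.
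\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:anchor}]
Choose $j$ such that $Q^{-j}$ has no Abelian embeddings, and consider an Abelian embedding of the query distribution of $\mc G_{j,\eta}$. For each $x\in\supp(Q)$, both $x$ and $(\perp,x^{-j})$ are supported, so $\sigma_j(x^j)=\sigma_j(\perp)$. By pairwise connectivity every question of player $j$ occurs, so $\sigma_j$ is constant. Absorbing this constant into another map gives an embedding of $Q^{-j}$, so the other maps are constant too. Now apply Theorem~\ref{thm:main} with gap $(1-\eta)\epsilon$.
\end{proof}

\subsection{Strategy for a Single Copy of the Game}

The next lemma is the embedding argument for free games~\cite{CS14,JPY14,CWY15}, stated so that the embedded coordinate has distribution $Q$.

Fix a state $\psi$ and $N\in\N$. For each $j\in[k]$ and $y\in(\mc X^j)^N$, suppose we are given positive semidefinite operators on $\mc H^j$ satisfying
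\[ \sum_{b\in\mc A^j}P^j_{y,i,b}=P^j_y\leq I\qquad\text{for every }i\in[N]. \]
The operator $P^j_y$ describes an event for player $j$, and $P^j_{y,i,b}$ describes that event together with the answer $b$ in coordinate $i$. With $y\sim(Q^\times)^{\otimes N}$, define
\[ p=\E_y\Big\langle\psi,\bigotimes_jP^j_{y^j}\psi\Big\rangle,\qquad
p'=\E_{i\in[N]}\ \E_{x\sim Q}\ \E_{y\,|\,y_i=x}\ \sum_{a:V(x,a)=1}\Big\langle\psi,\bigotimes_jP^j_{y^j,i,a^j}\psi\Big\rangle. \]
Since $Q^\times$ has full support, $p=0$ implies $p'=0$.

\begin{lemma}\label{lem:embed}
If $p>0$, then $\sqrt{p'}\leq\sqrt{vp}+C_1\sqrt{p\ln(1/p)/N}$.
\end{lemma}
\begin{proof}
Write $\mu^j=(Q^j)^{\otimes N}$. Define contractions $K^j:\mc H^j\to\C^{(\mc X^j)^N}\otimes\mc H^j$ and a unit vector $\Phi$ by
\[ K^j\xi=\sum_y\sqrt{\mu^j(y)}\ |y\rangle\otimes(P^j_y)^{1/2}\xi,\qquad \Phi=p^{-1/2}\Big(\bigotimes_jK^j\Big)\psi. \]
Let $R^j_{i,q}$ be $Q^j(q)^{-1/2}$ times the projection onto $y_i=q$ in player $j$'s new register. We first find unitaries $U^j_{i,q}$ on player $j$'s space with
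\begin{equation}\label{eq:uhlmann}
\E_{i\in[N]}\ \E_{q\sim Q^j}\big\|(R^j_{i,q}-U^j_{i,q})\Phi\big\|^2\leq\frac{\ln(1/p)}N.
\end{equation}

Fix $j$, and let $B$ denote the registers of the other players. Measure player $j$'s new register in $\Phi$, obtaining $Y$. The joint state of $Y$ and $B$ is $\omega=\sum_y|y\rangle\langle y|\otimes\rho_y$. Let $\rho=\sum_y\rho_y$, and let $\omega_i$ be the marginal of $\omega$ on $Y_iB$. Let $\sigma$ be the normalized marginal on $B$ of $(\bigotimes_{l\neq j}K^l)\psi$, a vector of norm at most $1$. Since $P^j_y\leq I$, we have $\omega\leq p^{-1}\mu^j\otimes\sigma$. By Items~3 and~1 of Fact~\ref{fact:quantum},
\begin{align*}
\sum_iD(\omega_i\|Q^j\otimes\rho)&=\sum_i\Big(\E\ln\frac1{Q^j(Y_i)}-H(Y_i|B)\Big)\\
&\leq D(\omega\|\mu^j\otimes\rho)=D(\omega\|\mu^j\otimes\sigma)-D(\rho\|\sigma)\leq\ln(1/p).
\end{align*}
Let $\rho_{i,q}$ be the marginal of $R^j_{i,q}\Phi$ on $B$, so that $\omega_i=\sum_qQ^j(q)\,|q\rangle\langle q|\otimes\rho_{i,q}$. By Uhlmann's theorem, we can choose $U^j_{i,q}$ with $\langle U^j_{i,q}\Phi,R^j_{i,q}\Phi\rangle=\textnormal{Fid}(\rho,\rho_{i,q})$. Since $\E_q\|R^j_{i,q}\Phi\|^2=1$,
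\[ \E_{q\sim Q^j}\big\|(R^j_{i,q}-U^j_{i,q})\Phi\big\|^2=2-2\,\textnormal{Fid}(\omega_i,Q^j\otimes\rho)\leq D(\omega_i\|Q^j\otimes\rho). \]
This proves~\eqref{eq:uhlmann}.

For $x\in\mc X$, put $R_{i,x}=\bigotimes_jR^j_{i,x^j}$ and $U_{i,x}=\bigotimes_jU^j_{i,x^j}$. Replace the factors of $R_{i,x}$ by those of $U_{i,x}$ one at a time. At each step the other factors commute with the one being replaced, and their product has norm at most $\alpha^{-1/2}$. So~\eqref{eq:uhlmann} gives
\begin{equation}\label{eq:hybrid}
\Big(\E_i\E_{x\sim Q}\|(R_{i,x}-U_{i,x})\Phi\|^2\Big)^{1/2}\leq C_1\sqrt{\ln(1/p)/N}.
\end{equation}

Choose measurements $(B^j_{y,i,b})_b$ with $(P^j_y)^{1/2}B^j_{y,i,b}(P^j_y)^{1/2}=P^j_{y,i,b}$. To obtain them, conjugate $P^j_{y,i,b}$ by $(P^j_y)^{-1/2}$ on the support of $P^j_y$, and assign the kernel to an arbitrary answer. For a fixed $i$, consider the following strategy for $\mc G$:
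\begin{enumerate}
\item The players share $\Phi$.
\item On question $q$, player $j$ applies $U^j_{i,q}$ and measures the new register, obtaining $y$.
\item Player $j$ answers according to the measurement $(B^j_{y,i,b})_b$.
\end{enumerate}
If all $\mc H^j$ are one-dimensional, then $\Phi$ is a product vector and this strategy is classical. So in both models it wins with probability at most $v$. Define
\[ W_{i,x}=\sum_{a:V(x,a)=1}\ \bigotimes_j\Big(\sum_y|y\rangle\langle y|\otimes B^j_{y,i,a^j}\Big),\qquad 0\leq W_{i,x}\leq I. \]
Then $\E_i\E_{x\sim Q}\|W_{i,x}^{1/2}U_{i,x}\Phi\|^2\leq v$. Expanding the definitions gives $\E_i\E_{x\sim Q}\|W_{i,x}^{1/2}R_{i,x}\Phi\|^2=p'/p$. The lemma follows from~\eqref{eq:hybrid} and the triangle inequality.
\end{proof}

\subsection{Final Induction}

\begin{proof}[Proof of Lemma~\ref{lem:noisy}]
For $0\leq l\leq t$, run the experiment on the same $m+t$ coordinates with $|T|=l$, and let $p_l$ be the probability of winning $T$. We show by induction that $p_l\leq w^l$. Clearly $p_0=1$.

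Let $l<t$. Fix a set $T$ of size $l$, questions $x_T$, and answers $a_T$ that win on $x_T$. Let $P^j_y$ be the operator for player $j$ answering $a_T^j$ on $T$, given questions $x_T^j$ on $T$ and $y$ elsewhere. Let $P^j_{y,i,b}$ also specify the answer $b$ in a coordinate $i\notin T$. These operators define numbers $p,p'$ as above, with $N=m+t-l\geq m$. Moreover,
\[ p_l=\E_{T,x_T}\sum_{a_T}p,\qquad p_{l+1}=\E_{T,x_T}\sum_{a_T}p', \]
where the sums are over winning answers. If $p_l=0$, then $p_{l+1}=0$. Otherwise, Jensen's inequality gives $\E_{T,x_T}\sum_{a_T}p\ln(1/p)\leq p_l\ln(|\mc A|^l/p_l)$. By Lemma~\ref{lem:embed} and Minkowski's inequality,
\[ \sqrt{p_{l+1}}\leq\sqrt{vp_l}+C_1\sqrt{\frac{p_l\ln(e|\mc A|^t/p_l)}m}. \]
The right side is increasing in $p_l\in(0,1]$, so we may replace $p_l$ by $w^l$. Since $w\geq\alpha$, we have $\ln(e|\mc A|^t/w^l)\leq tL$. The assumption on $m$ now gives
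\[ p_{l+1}\leq w^l\Big(\sqrt v+\frac\epsilon{12}\Big)^2\leq w^l\Big(v+\frac\epsilon4\Big)=w^{l+1}.\qedhere \]
\end{proof}

\subsection{Some Remarks}

Among distributions whose marginals have full support, the conclusion of Theorem~\ref{thm:complex} holds exactly when there are no Abelian embeddings. Indeed, composing a non-trivial embedding with a suitable character gives unimodular functions $f^j$, not all constant, with $\prod_jf^j=1$ on $\supp(Q)$. Then $\zeta=\prod_j\E f^j$ has $|\zeta|<1$. The correlation under $Q_z$ is $1-z(1-\zeta)$, which has modulus greater than $1$ for every real $z<0$. So removing the anchor in Corollary~\ref{cor:anchor} would need an additional idea.

\section{Lower Bounds for Games with Abelian Embeddings}\label{sec:lower}

We prove Theorem~\ref{thm:lower}, beginning with its last sentence.

\subsection{Three Players with Binary Questions}

Let $Q$ be uniform over $\{(1,0,0),(0,1,0),(0,0,1)\}$. Let $n=B^2$, and divide $[n]$ into $B$ blocks of size $B$. An answer of player $j$ consists of a coordinate $i\in[n]$, a $0/1$ string $g^j$ indexed by the block of $i$, and a vector $h^j\in\{0,\dots,B\}^B$ indexed by the blocks. Thus $s=O(\sqrt n\log n)$. For an integer $R$ chosen below, the verifier checks that:
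\begin{enumerate}
\item all three players name the same $i$, and $g^j_i$ equals the question of player $j$;
\item the entry of $h^j$ at the block of $i$ equals the Hamming weight of $g^j$;
\item $g^1+g^2+g^3=\mathbf 1$ and $h^1+h^2+h^3=B\cdot\mathbf 1$;
\item $\|h^1-h^2\|_2^2=R$.
\end{enumerate}

\paragraph{The repeated game.}
In coordinate $i$, each player reports $i$, the player's questions on the block of $i$, and the sums of the player's questions over all blocks. The first three checks always pass. The last is the same in all coordinates, and its left side lies in $\{0,\dots,B^3\}$. Taking $R$ to be the most likely value gives $\val(\mc G^{\otimes n})\geq1/(B^3+1)$.

\paragraph{A single copy.}
Suppose that a deterministic strategy wins all three questions. By connectivity, it always names the same $i$. Write $g^j(q)$ and $h^j(q)$ for the answers of player $j$ on question $q$. By the third check, for each $j$,
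\[ g^j(1)-g^j(0)=\mathbf 1-\sum_lg^l(0)=:\delta. \]
No entry of $\delta$ is $-1$: at such an entry all three $g^l(0)$ would equal $1$, making the entry $-2$. So $\delta\geq0$, and $\delta_i=1$ by the first check. In the same way, $h^j(1)-h^j(0)=\Delta$ does not depend on $j$, and $\Delta\neq0$ by the second check.

Let $h=h^1(0)-h^2(0)$. The last check says that $h+\Delta$, $h-\Delta$ and $h$ have the same Euclidean norm, which forces $\Delta=0$. This is a contradiction, so $\val(\mc G)\leq2/3$.

Now suppose that an entangled strategy wins with probability greater than $2/3$, so that its three losing probabilities sum to less than $1$. Run it on $(0,0,0)$. For each $j$, the answers of the other two players are distributed as on the question that gives $1$ to player $j$. By a union bound, with positive probability all three pairs of answers can be completed to winning answers. This gives a perfect deterministic strategy, which is impossible. So $\val^*(\mc G)\leq2/3$.\qed

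\subsection{Arbitrary Powers of the Answer Length}

Let $d=2^{D-1}$, and name the $d+2$ players $*,0,1,\dots,d$. The verifier draws $(x,y)$ uniformly from $\{0,\dots,2d\}\times\{0,\dots,d^2\}$. Player $*$ receives $x$, and player $l$ receives $y+lx$. This defines $Q$.

Identify the $n=B^D$ coordinates with the leaves of a complete $B$-ary tree of depth $D$. For each node $\nu$, define a polynomial $P_\nu$ on $\Z^n$ as follows. At a leaf $i$, let $P_i(u)=u_i$. At an internal node, let $P_\nu$ be the sum of the squares of the polynomials of its children. If $\nu$ has height $h$, then $P_\nu$ is homogeneous of degree $m_\nu=2^h$, and $m_\nu\leq d$ unless $\nu$ is the root. For $\mathbf x,\mathbf y\in\Z^n$, the coefficient of $l^{m_\nu}$ in $P_\nu(\mathbf y+l\mathbf x)$ is $P_\nu(\mathbf x)$. Taking finite differences in $l$ gives
\begin{equation}\label{eq:difference}
m_\nu!\cdot P_\nu(\mathbf x)=\sum_{l=0}^{m_\nu}(-1)^{m_\nu-l}\binom{m_\nu}l P_\nu(\mathbf y+l\mathbf x).
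\end{equation}
On question vectors, all these polynomials take values in $\{0,\dots,M\}$, where $M=(3d^2B)^{2^D}=n^{O_D(1)}$.

For a leaf $i$, let $\mc N(i)$ be the set of the $DB$ nodes whose parent is an ancestor of $i$. An answer consists of a leaf $i$ and a label in $\{0,\dots,M\}$ for each node of $\mc N(i)$. Thus $s=O_D(n^{1/D}\log n)$. For an integer $R$ chosen below, the verifier checks that:
\begin{enumerate}
\item all players name the same leaf $i$;
\item for each $\nu\in\mc N(i)$, the labels at $\nu$ satisfy~\eqref{eq:difference}, with the label of player $*$ in place of $P_\nu(\mathbf x)$ and that of player $l$ in place of $P_\nu(\mathbf y+l\mathbf x)$;
\item the label of player $*$ at $i$ equals $x$;
\item for player $*$, the label at each proper ancestor of $i$ is the sum of the squares of the labels of its children, where the root is given the label $R$.
\end{enumerate}

\paragraph{The repeated game.}
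In coordinate $i$, each player reports $i$ and the values of the $P_\nu$ on that player's question vector. All coordinates are won whenever $P_{\textnormal{root}}(\mathbf x)=R$. Taking $R$ to be the most likely value gives $\val(\mc G^{\otimes n})\geq1/(M+1)$.

\paragraph{A single copy.}
Suppose that a deterministic strategy wins every supported question. Players $*$ and $0$ receive independent questions, so the leaf $i$ is always the same. Let $f_\nu(x)$ be the label that player $*$ gives to $\nu\in\mc N(i)$ on question $x$. By the second check, there are functions $g_l$ such that
\[ f_\nu(x)=\sum_{l=0}^{m_\nu}g_l(y+lx) \]
on the whole grid of pairs $(x,y)$. The difference operator in direction $(1,-l)$ annihilates the $l$-th term. Apply these $m_\nu+1$ operators at the point $(x,d^2)$, for $0\leq x\leq2d-m_\nu-1$. All points involved lie in the grid, because $\sum_{l\leq m_\nu}l\leq d^2$. So the differences of order $m_\nu+1$ of $f_\nu$ vanish, and $f_\nu$ agrees on $\{0,\dots,2d\}$ with a real polynomial of degree at most $d$.

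The function $f_i(x)=x$ is not constant. Suppose that one child of an ancestor of $i$ has a non-constant label. The sum of the squares of the children's polynomials is then a non-constant polynomial of degree at most $2d$, so it is not constant on the $2d+1$ points $\{0,\dots,2d\}$. Going up the tree, the label of the root is not constant. But that label is $R$, a contradiction. Since $Q$ is uniform on its support, $\val(\mc G)\leq1-1/|\supp(Q)|$.\qed

\appendix
\section{A Two-Constants Estimate}

We use the following classical consequence of the two-constants theorem.

\begin{lemma}\label{lem:twoconst}
Let $0<\eta<r$ and $0<b\leq B$. Let $u$ be a polynomial with $|u|\leq B$ on the disc $|z|\leq r$ and $|u|\leq b$ on the segment $[\eta,r]$. Then $|u(0)|\leq b\,(B/b)^{2\sqrt{\eta/r}}$.
\end{lemma}
\begin{proof}
By scaling, assume that $r=1$. Let $\Omega$ be the open unit disc with the slit $[\eta,1)$ removed. Since $\ln|u|$ is subharmonic, $|u(0)|\leq b(B/b)^\omega$, where $\omega$ is the harmonic measure of the unit circle in $\Omega$, seen from $0$.

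The map $K(z)=z/(1+z)^2$ sends the disc conformally onto $\C\setminus[1/4,\infty)$. It sends the slit onto $[a,1/4)$, where $a=K(\eta)\leq\eta$. So $z\mapsto\sqrt{a-K(z)}$ maps $\Omega$ conformally onto the right half-plane. It takes $0$ to $\sqrt a$, and it takes the two sides of the slit to the part of the imaginary axis within distance $\sqrt{1/4-a}$ of the origin. Hence
\[ \omega=\frac2\pi\arctan\frac{\sqrt a}{\sqrt{1/4-a}}=\frac2\pi\arcsin(2\sqrt a)\leq2\sqrt\eta.\qedhere \]
\end{proof}

\begin{thebibliography}{BBKLMM26}

\bibitem[BBKLMM26]{BBKLMM26} A.~Bhangale, M.~Braverman, S.~Khot, Y.~P.~Liu, D.~Minzer, and K.~Mittal. An analytical approach to parallel repetition via CSP inverse theorems. In \emph{STOC}, 2026. Numbering refers to the arXiv version of November 2025.

\bibitem[Beh46]{Beh46} F.~A.~Behrend. On sets of integers which contain no three terms in arithmetical progression. \emph{Proc. Nat. Acad. Sci. USA}, 32, 1946.

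\bibitem[BH23]{BH23} A.~Bene Watts and J.~W.~Helton. 3XOR games with perfect commuting operator strategies have perfect tensor product strategies and can be decided in polynomial time. \emph{Comm. Math. Phys.}, 2023.

\bibitem[BKLM24]{BKLM24} A.~Bhangale, S.~Khot, Y.~P.~Liu, and D.~Minzer. On approximability of satisfiable $k$-CSPs: VII. Preprint, 2024.

\bibitem[BM26]{BM26} M.~Braverman and D.~Minzer. Parallel repetition for $k$-player XOR games. arXiv:2610.30455.

\bibitem[BrM09]{BrM09} M.~R.~Bridson and C.~F.~Miller III. Structure and finiteness properties of subdirect products of groups. \emph{Proc. London Math. Soc.}, 98, 2009.

\bibitem[BVY17]{BVY17} M.~Bavarian, T.~Vidick, and H.~Yuen. Hardness amplification for entangled games via anchoring. In \emph{STOC}, 2017.

\bibitem[CS14]{CS14} A.~Chailloux and G.~Scarpa. Parallel repetition of entangled games with exponential decay via the superposed information cost. In \emph{ICALP}, 2014.

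\bibitem[CWY15]{CWY15} K.-M.~Chung, X.~Wu, and H.~Yuen. Parallel repetition for entangled $k$-player games via fast quantum search. In \emph{CCC}, 2015.

\bibitem[DHVY17]{DHVY17} I.~Dinur, P.~Harsha, R.~Venkat, and H.~Yuen. Multiplayer parallel repetition for expanding games. In \emph{ITCS}, 2017.

\bibitem[DSV15]{DSV15} I.~Dinur, D.~Steurer, and T.~Vidick. A parallel repetition theorem for entangled projection games. \emph{Comput. Complexity}, 24, 2015.

\bibitem[FV02]{FV02} U.~Feige and O.~Verbitsky. Error reduction by parallel repetition---a negative result. \emph{Combinatorica}, 22, 2002.

\bibitem[Gem26]{Gem26} Gemini. Exponential parallel repetition for all multiplayer games. Preprint, \texttt{github.com/google/gemini-math}, 2026.

\bibitem[GHMRZ22]{GHMRZ22} U.~Girish, J.~Holmgren, K.~Mittal, R.~Raz, and W.~Zhan. Parallel repetition for all 3-player games over binary alphabet. In \emph{STOC}, 2022.

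\bibitem[Haa85]{Haa85} U.~Haagerup. Injectivity and decomposition of completely bounded maps. In \emph{Lecture Notes in Math.} 1132, Springer, 1985.

\bibitem[Hol09]{Hol09} T.~Holenstein. Parallel repetition: Simplifications and the no-signaling case. \emph{Theory Comput.}, 5, 2009.

\bibitem[IK10]{IK10} R.~Impagliazzo and V.~Kabanets. Constructive proofs of concentration bounds. In \emph{RANDOM}, 2010.

\bibitem[Jai26]{Jai26} R.~Jain. Parallel repetition for entangled games via conditional relative entropy. arXiv:2610.21410.

\bibitem[JPY14]{JPY14} R.~Jain, A.~Pereszl\'enyi, and P.~Yao. A parallel repetition theorem for entangled two-player one-round games under product distributions. In \emph{CCC}, 2014.

\bibitem[LLM26]{LLM26} Y.~P.~Liu, S.~Lovett, and K.~Mittal. Improved parallel repetition for GHZ-supported games via spreadness. In \emph{CCC}, 2026.

\bibitem[Mit26]{Mit26} K.~Mittal. Exponential parallel repetition for all multiplayer games: An exposition. arXiv:2612.19512.

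\bibitem[Ope26]{Ope26} OpenAI. Threshold parallel repetition for finite-dimensional entangled games. Preprint, \texttt{github.com/openai/math}, 2026.

\bibitem[Ran61]{Ran61} R.~A.~Rankin. Sets of integers containing not more than a given number of terms in arithmetical progression. \emph{Proc. Roy. Soc. Edinburgh Sect. A}, 65, 1961.

\bibitem[Raz98]{Raz98} R.~Raz. A parallel repetition theorem. \emph{SIAM J. Comput.}, 27, 1998.

\bibitem[Razb03]{Razb03} A.~A.~Razborov. Quantum communication complexity of symmetric predicates. \emph{Izv. Math.}, 67, 2003.

\bibitem[She16]{She16} A.~A.~Sherstov. The multiparty communication complexity of set disjointness. \emph{SIAM J. Comput.}, 45, 2016.

\bibitem[Tom16]{Tom16} M.~Tomamichel. \emph{Quantum Information Processing with Finite Resources}. Springer, 2016.

\bibitem[Ver96]{Ver96} O.~Verbitsky. Towards the parallel repetition conjecture. \emph{Theoret. Comput. Sci.}, 157, 1996.

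\bibitem[Wat18]{Wat18} J.~Watrous. \emph{The Theory of Quantum Information}. Cambridge University Press, 2018.

\bibitem[Yue16]{Yue16} H.~Yuen. A parallel repetition theorem for all entangled games. In \emph{ICALP}, 2016.

\bibitem[ZWH26]{ZWH26} Y.~Zhao, Y.~Wang, and M.~Huang. Exponential decay of the entangled bias of three-player XOR games. arXiv:2612.50019.

\end{thebibliography}

\end{document}
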